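\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\X}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[The $L^1\times L^\infty$ endpoint for the bilinear Hilbert transform]
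{Failure of the $L^1\times L^\infty\longrightarrow L^{1,\infty}$ estimate
for the bilinear Hilbert transform and a doubly logarithmic substitute}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B20; Secondary 42B25, 37A30}
\keywords{Bilinear Hilbert transform, bilinear maximal function,
endpoint estimates, double recurrence}

\begin{document}

\begin{abstract}
By the theorem of Lacey and Thiele, the bilinear Hilbert transform
$$
 H(f,g)(x)=\mathrm{p.v.}\int_\R f(x-y)\,g(x-\alpha y)\,\frac{dy}{y},
 \qquad \alpha\ne0,1,
$$
maps $L^p\times L^\infty$ to $L^p$ for $1<p<\infty$. We show that it does
not map $L^1\times L^\infty$ to $L^{1,\infty}$, and that it has no
weak-type bound on $L^1\times L^q$ for any $q$. The failure is doubly
logarithmic. For bounded $g$, a weak-type bound in $f$ requires at least
$L\log\log L$, and we prove such a bound on $L(\log\log L)^{11}$.
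The counterexample also shows that the bilinear maximal function has no
weak-type bound on $L^1\times L^q$ for any finite $q$. As a consequence,
Bourgain's double recurrence theorem fails on
$L^1\times\bigcap_{q<\infty}L^q$ in every nonatomic ergodic system.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

The Hilbert transform and the Hardy--Littlewood maximal operator are of weak
type $(1,1)$. For bilinear operators that integrate $f\otimes g$ over a plane
curve, much less is known when an input lies in $L^1$. For the circle, Christ
and Zhou \cite{CZ} proved that the lacunary maximal operator is bounded on
$L^p\times L^q$ for $p,q>1$. Lee, Li, Wen and Wu \cite{LLWW} showed that its
weak-type estimate at $p=q=1$ is false, even on $H^1\times H^1$, and that the
same is true for spheres in all dimensions.

This paper concerns the straight line, which is the classical case. Fix
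$\alpha\in\R\setminus\{0,1\}$, and define the bilinear Hilbert transform and
the bilinear maximal function by
\begin{align*}
 H(f,g)(x)&=\mathrm{p.v.}\int_\R f(x-y)g(x-\alpha y)\,\frac{dy}y,\\
 \M(f,g)(x)&=\sup_{t>0}\frac1{2t}\int_{-t}^t|f(x-y)g(x-\alpha y)|\,dy.
\end{align*}
Let $1/r=1/p+1/q$. Lacey and Thiele \cite{LT1,LT2} proved that
$H:L^p\times L^q\to L^r$ when $1<p,q\le\infty$ and $2/3<r<\infty$, and Lacey
\cite{La} proved the same for $\M$. The boundary of this range was studied in
\cite{BG,CGMS,DPT}, and for the Walsh model in \cite{DD}. Two parts of the
endpoint problem were settled recently. Di Plinio and Hu proved the weak-type
bound for $H$ when $r=2/3$ and $1<p,q<2$, see \cite{Hu}. Alves and Grafakos
\cite{AG}, building on work of Assani and Buczolich \cite{AB}, showed that
$H$ and $\M$ are not of restricted weak type at the corner $p=q=1$.

These results do not address the edge $p=1$, $q>1$. Its most favorable point
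is $q=\infty$, where the question is the direct analogue of Kolmogorov's
theorem.

\textbf{Question.} Is it true that
\begin{equation}\label{eq:Q}
 \|H(f,g)\|_{L^{1,\infty}(\R)}\lesssim\|f\|_{L^1(\R)}\|g\|_{L^\infty(\R)}\,?
\end{equation}

The estimate holds for the excluded values $\alpha=0,1$, and it holds
trivially for $\M$. As far as we know, it has been open for every other
$\alpha$, and the known substitutes \cite{BG,CGMS,DPT} lose at least one power
of a single logarithm. We answer the question in the negative.

\begin{theorem}\label{thm:main}
Let $\alpha\ne0,1$. There is $c>0$ such that, for every sufficiently small
$\eps>0$, there are finite unions of intervals $F,G\subset[1,2]$ with
$|F|\le\eps$ and
$$
 \bigl|\{x\in[1,2]:|H(\one_F,\one_G)(x)|>c\,\eps\log\log(1/\eps)\}\bigr|\ge c.
$$
Consequently, \eqref{eq:Q} is false, and $H$ is not of restricted weak type
on $L^1\times L^q$ for any $1\le q\le\infty$.
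\end{theorem}

Replacing $\alpha$ by $1/\alpha$ gives the same conclusion on $L^p\times L^1$.
Our second theorem shows that the double logarithm is the correct scale. Let
$H_{t_0,t_1}$ denote $H$ with the integration restricted to $t_0<|y|<t_1$.

\begin{theorem}\label{thm:upper}
Let $\alpha\ne0,1$ and $\Phi(t)=t\,(\log\log(e^e+t))^{11}$. If
$\|g\|_\infty\le1$, then
\begin{equation}\label{eq:modular}
 |\{x\in\R:|H_{t_0,t_1}(f,g)(x)|>\lambda\}|
 \le C_\alpha\int_\R\Phi\Bigl(\frac{|f(x)|}\lambda\Bigr)dx
\end{equation}
for all $\lambda>0$ and $0<t_0<t_1<\infty$. Hence the same bound holds for
$H(f,g)$ whenever the truncations converge to it almost everywhere.
\end{theorem}

We have not optimized the exponent $11$. By Theorem~\ref{thm:main} it cannot
be lowered below $1$, and we do not know whether $1$ suffices.

For the maximal function, the trivial estimate at $q=\infty$ turns out to be
the only weak-type estimate on the edge.

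\begin{theorem}\label{thm:max}
Let $\alpha\ne0,1$. There are $c,C>0$ such that, for every sufficiently small
$\eps>0$, there are finite unions of intervals $F,G\subset[1,2]$ with
$$
 |F|\le\eps,\qquad |G|\le\frac C{\log\log(1/\eps)},\qquad
 |\{x\in[1,2]:\M(\one_F,\one_G)(x)>c\,\eps\}|\ge c.
$$
Consequently, $\M$ is of weak type on $L^1\times L^q$ if and only if
$q=\infty$.
\end{theorem}

\textbf{Strategy of the proofs.}
Write $u=x-y$, $v=x-\alpha y$ and $\beta=1-\alpha$, so that
\begin{equation}\label{eq:line}
 v=\beta x+\alpha u .
\end{equation}
If $f$ lives where $\alpha\lambda u$ is nearly an integer, then
$\lambda v\approx\beta\lambda x$ modulo $1$. A concentrated function $f$
therefore copies the fine-scale position of $x$ to $v$, at no cost in
$\|f\|_1$. We let each point follow a path in a binary tree of depth $D$,
with one scale for each vertex. When $u$ turns left at a vertex where $x$ and
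$v$ turn right, the copying forces $v$ to follow $x$ down to its leaf. Thus
one small piece of $g$ is used at about $D$ different scales. There are $2^D$
vertices, so $\log\log\|f\|_\infty\approx D$.

For Theorem~\ref{thm:upper}, suppose $0\le f\le A$. By Chang's lemma, the
large Fourier coefficients of $f$ on an interval are generated by
$(\log A)^{O(1)}$ frequencies, so their mutual distances occupy only
$(\log A)^{O(1)}$ dyadic scales. We show that the loss in the time-frequency
analysis is a power of the logarithm of this number.

We borrow several devices. Assigning a pair of points to the scale at which
their paths separate, and finishing with two moments and a choice of signs,
follows \cite{LLWW}. The closest earlier counterexamples for the line are
those of \cite{AB,AG}. Prescribing phases by independent frequencies is the
idea of Kolmogorov's divergent Fourier series. The upper bound uses the
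embedding theorem of Do and Thiele \cite{DT}, stopping arguments as in
\cite{DO,CDO}, a Calder\'on--Zygmund decomposition in the spirit of
\cite{NOT}, the entropy proof \cite{Le} of Chang's lemma \cite{Ch}, and the
dyadic splitting of Rademacher and Menshov.

\textbf{Organization.}
Section~\ref{sec:outline} fixes notation and outlines the counterexample.
Section~\ref{sec:vertex} constructs the functions for one vertex, and
Section~\ref{sec:tree} arranges them in a tree. Theorems~\ref{thm:main} and
\ref{thm:max} are proved in Sections~\ref{sec:completion} and \ref{sec:max}.
Sections~\ref{sec:packets}--\ref{sec:global} prove Theorem~\ref{thm:upper}
and do not use the counterexample. Section~\ref{sec:app} gives applications
to Orlicz spaces, Hardy spaces and ergodic averages.

\section{Notation and outline of the proof}\label{sec:outline}

Implicit constants depend only on $\alpha$ and on auxiliary functions fixed
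once and for all. The variables $u,v,x,y$ are related as in \eqref{eq:line}.
We write $e(x)=e^{2\pi ix}$, let $\langle x\rangle\in[-\frac12,\frac12)$ be
the residue of $x$ modulo $1$, and put $\|x\|=|\langle x\rangle|$. Weak
convergence means weak-$*$ convergence in $L^\infty(\R)$. For the
counterexample we need one case of the Lacey--Thiele theorem \cite{LT2},
\begin{equation}\label{eq:LT}
 \|H(f,g)\|_2\lesssim\|f\|_4\|g\|_4 .
\end{equation}

Call a set \emph{elementary} if it is a finite Boolean combination of sets
$\{x:\gamma x\in J+\Z\}$, where $\gamma\ne0$ and $J$ is an interval. By Weyl's
equidistribution theorem, an elementary set $S$ has a density $d(S)$, and
$\one_S(\lambda\,\cdot)\to d(S)$ weakly as $|\lambda|\to\infty$.

Put $\varrho=\max\{|\beta|,|\beta|^{-1}\}$ if $|\beta|\ne1$, and $\varrho=2$
otherwise. Then $\varrho>1$ and $|\beta|=\varrho^j$ with $j\in\{-1,0,1\}$. The
construction takes place in
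$$
 I_*=[1,\min\{2,\varrho^{1/2}\}].
$$

Let $D=\lfloor\frac12\log\log(1/\eps)\rfloor$. A \emph{vertex} $\nu$ is a
binary word of length $|\nu|<D$, and a \emph{leaf} $\omega$ is a binary word
of length $D$. The left and right children of $\nu$ are $\nu0$ and $\nu1$.
Words are ordered lexicographically, each word preceding its extensions. The
proof of Theorem~\ref{thm:main} has four steps.

\smallskip\noindent\emph{1. One vertex.}
We split a given set $U$ into a left part carrying a function $a$ and a right
part carrying a function $b$. The function $H(a,b)$ correlates with $b$, and
the oscillating factor of $b$ is almost invariant under $x\mapsto\beta x$.

\smallskip\noindent\emph{2. The tree.}
Iteration gives sets $U_\nu$ and unimodular functions $g_\nu$ on them. On the
set belonging to a leaf, we concentrate $f$ at the frequencies of all later
vertices.

\smallskip\noindent\emph{3. Two moments.}
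The correlations at the $D$ levels add up. For a fixed proportion of the
points $x\in U_\omega$, taken over all leaves, we get
$|H(fz_\omega,g_\omega)(x)|\gtrsim D$, where $|z_\omega|\le1$.

\smallskip\noindent\emph{4. One pair of functions.}
A Riesz product stores all the functions $fz_\omega$ in one nonnegative
function. A choice of signs then combines the functions $g_\omega$.

\section{The functions attached to one vertex}\label{sec:vertex}

Let $\delta>0$ be small and $K=\lceil\delta^{-3}\rceil$. We first construct a
piecewise linear coordinate that is almost invariant under multiplication by
$\beta$. This is an explicit form of Rokhlin's lemma.

Call $k\ge0$ a \emph{marker} for $x$ if $0<\|\varrho^kx\|\le\delta$. If $k$ is
the least marker in $\{1,\dots,K\}$, put
$\Lambda(x)=\varrho^k\sgn\langle\varrho^kx\rangle$. If there is none, put
$\Lambda(x)=\varrho$.

\begin{lemma}\label{lem:rokhlin}
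Outside an elementary set of density $O(\delta)$ we have
$\beta\Lambda(\beta x)=\Lambda(x)$.
\end{lemma}

\begin{proof}
Suppose that $x$ has a marker in $\{2,\dots,K-1\}$ and that $0,1$ are not
markers. Replacing $x$ by $\beta x$ then lowers the least marker in
$\{1,\dots,K\}$ by $j$ and multiplies its sign by $\sgn\beta$. This gives the
identity.

Each $k$ is a marker on a set of density $2\delta$. Two indices $k\ne k'$ are
both markers on a set of density $4\delta^2+O(\varrho^{-|k-k'|})$, as one sees
by counting periods of the finer set inside each interval of the coarser set.
The number of markers in $\{2,\dots,K-1\}$ thus has mean $2\delta(K-2)$ and
variance $O(K)$. By Chebyshev's inequality, it vanishes on a set of density
$O(K^{-1}\delta^{-2})=O(\delta)$.
\end{proof}

\begin{proposition}\label{prop:vertex}
There is $c_0>0$, depending only on $\alpha$, with the following property. Let
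$\delta$ be small, let $U\subset I_*$, and let $\phi$ be a step function with
$|\phi|=\one_U$. There are step functions $a,b$ on $\R$ with $|a|+|b|=1$ and
$ab=0$, and elementary sets $S,Z$ with $d(S)\ge\exp(-\delta^{-4})$ and
$d(Z)\lesssim\delta$, such that
\begin{equation}\label{eq:invariance}
 b(\beta x+s)=b(x)\qquad(x\notin Z,\ s\in S).
\end{equation}
Moreover, for arbitrarily large $\lambda$, the functions
$a_\lambda=\one_U\,a(\lambda\,\cdot)$ and $b_\lambda=\phi\,b(\lambda\,\cdot)$
satisfy
\begin{gather}
 \Bigl|\int H(a_\lambda,b_\lambda)\,\overline{b_\lambda}\Bigr|\ge c_0|U|,
 \label{eq:correlation}\\
 |\{x:b_\lambda(x)\ne0,\ \M(a_\lambda,b_\lambda)(x)>c_0\}|\ge c_0|U|.
 \label{eq:positive}
\end{gather}
\end{proposition}

\begin{proof}
We may assume $|U|>0$. Let $\mathcal R=[0,\frac12)+\Z$ and
$\mathcal L=\R\setminus\mathcal R$. For a large number $N$ and $\mu\in\R$, put
$$
 X(x)=Nx\Lambda(x),\qquad a=\sgn\Lambda\cdot\one_{\mathcal L}(X),\qquad
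 b^\mu=\one_{\mathcal R}(X)\,e(\mu X).
$$
Let $B_\lambda(\mu)=\int H(a_\lambda,b^\mu_\lambda)\overline{b^\mu_\lambda}$.
By \eqref{eq:LT}, $|B_\lambda(\mu)|\lesssim|U|$. The double integral defining
$B_\lambda(\mu)$ converges absolutely, because $u$ and $x$ range over disjoint
finite unions of intervals.

\smallskip\noindent\emph{Averaging in $\mu$.}
Fix a smooth odd function $m$, supported in $[-1,1]$, with $m(-\alpha s)/s>0$
for $0<|\alpha s|<1$. Write $m(z)=\int\psi(\mu)e(\mu z)\,d\mu$. Then
\begin{equation}\label{eq:averaged}
 \int\psi B_\lambda=\iint a_\lambda(u)\,b^0_\lambda(v)\,
 \overline{b^0_\lambda(x)}\,m\bigl(X(\lambda v)-X(\lambda x)\bigr)\frac{dy}y\,dx.
\end{equation}
Here $x,v\in I_*$. If $\Lambda(\lambda v)\ne\Lambda(\lambda x)$, then
$X(\lambda v)$ and $X(\lambda x)$ have opposite signs or differ by a factor of
at least $\varrho^{1/2}$, so the integrand vanishes for large $\lambda$.
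Otherwise $X(\lambda v)-X(\lambda x)=-\alpha s$, where
$s=\lambda N\Lambda(\lambda x)y$. Thus the inner integral is bounded, and it
involves only points $u,v$ within $C/(\lambda N)$ of $x$.

Call $x\in U$ regular if $\phi$ and $\Lambda(\lambda\,\cdot)$ are constant on
this neighborhood. The irregular points have measure $O(\varrho^K|U|/N)$ for
large $\lambda$. At a regular point the factor $\sgn\Lambda$ in $a$ corrects
the orientation of $s$, and the inner integral equals $\Psi(X(\lambda x))$,
where
$$
 \Psi(X)=\one_{\mathcal R}(X)\int\one_{\mathcal L}(X-s)\,
 \one_{\mathcal R}(X-\alpha s)\,\frac{m(-\alpha s)}s\,ds .
$$
The function $\Psi$ is bounded, nonnegative and $1$-periodic. Its integrand is
positive on a nonempty open set of pairs $(X,s)$. Indeed, if $\alpha<1$, take
$s>0$ small and $X$ slightly less than $s$. If $\alpha>1$, take $X$ slightly
above $0$ and $X-\alpha s$ slightly below $-\frac12$. Hence the mean $\bar\Psi$
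of $\Psi$ is positive.

On every interval where $\Lambda(\lambda\,\cdot)$ is constant,
$X(\lambda\,\cdot)$ is linear with slope at least $\lambda N$ in absolute
value. So, with $N$ fixed and large in terms of $\delta$, the real part of
\eqref{eq:averaged} is at least $\bar\Psi|U|/2$ for all large $\lambda$. By
Fatou's lemma there is $\mu\ne0$ with
$$
 \limsup_{\lambda\to\infty}|B_\lambda(\mu)|\gtrsim|U|.
$$
Also, the regular points with $\Psi(X(\lambda x))\ge\bar\Psi/2$ make up a fixed
proportion of $U$. At each of them, the mean of
$|a_\lambda(u)b^0_\lambda(v)|$ over $|\alpha s|\le1$ is bounded below. This
proves \eqref{eq:positive}, which depends only on $|b|$.

\smallskip\noindent\emph{Rounding the phase.}
Put $b=\one_{\mathcal R}(X)\,e(\lfloor n_0\mu X\rfloor/n_0)$. By
\eqref{eq:LT}, replacing $b^\mu$ by $b$ changes $B_\lambda(\mu)$ by
$O(|U|/n_0)$. This gives \eqref{eq:correlation} for a large integer $n_0$
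depending only on $\alpha$.

Let $\eta=\delta/K$, and let $S$ be the set of $s$ such that
$\|\gamma s\|\le\eta$ for all
$\gamma\in\{\varrho^k,N\varrho^k,\mu N\varrho^k:1\le k\le K\}$. By the
pigeonhole principle, $d(S)\ge\eta^{3K}\ge\exp(-\delta^{-4})$. Let $Z$ consist
of the exceptional set of Lemma~\ref{lem:rokhlin} and of all $x$ for which,
for some $k\le K$, one of the numbers $\varrho^k\beta x$,
$N\varrho^k\beta x$, $\mu N\varrho^k\beta x$ is within $\eta$ of
$\{0,\pm\delta\}+(2n_0)^{-1}\Z$. Then $d(Z)\lesssim\delta$. For $x\notin Z$
we have $X(\beta x)=X(x)$, and adding $s\in S$ to $\beta x$ changes neither
$\Lambda$ nor either factor of $b$. This proves \eqref{eq:invariance}.
\end{proof}

\section{The tree and the concentrated function}\label{sec:tree}

List the vertices in lexicographic order as $\nu_1,\dots,\nu_n$. Start with
$U_\varnothing=I_*$ and $g_\varnothing=f_0=\one_{I_*}$. At step $i$, write
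$\nu=\nu_i$ and apply Proposition~\ref{prop:vertex} with $\phi=g_\nu$. It
gives functions $a,b$, sets $S_\nu,Z_\nu$, and arbitrarily large admissible
values $\lambda=\lambda_\nu$. Define
$$
 a_\nu=\one_{U_\nu}\,a(\lambda_\nu\,\cdot),\qquad
 g_{\nu0}=g_\nu\,|a(\lambda_\nu\,\cdot)|,\qquad
 g_{\nu1}=g_\nu\,b(\lambda_\nu\,\cdot).
$$
The sets $U_{\nu0}=\{g_{\nu0}\ne0\}$ and $U_{\nu1}=\{g_{\nu1}\ne0\}$ partition
$U_\nu$. In particular,
\begin{equation}\label{eq:levels}
 \sum_\nu|U_\nu|=D|I_*|.
\end{equation}
Let $P_\nu$ be the union of the sets $U_\omega$ over the leaves that precede
$\nu$. These sets were defined at earlier steps. Put
$$
 f_i(u)=\begin{cases}
 f_{i-1}(u)\,d(S_\nu)^{-1}\one_{S_\nu}(\alpha\lambda_\nu u),&u\in P_\nu,\\
 f_{i-1}(u),&u\notin P_\nu.
 \end{cases}
$$
Since $U_{\nu_i}$ is disjoint from $P_{\nu_1},\dots,P_{\nu_i}$, we have $f_i=1$
on $U_{\nu_i}$. After the last step, put
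$f=f_{n+1}=f_n\,\delta^{-1}\one_{[0,\delta]+\Z}(\lambda\,\cdot)$ with $\lambda$
large. Then
\begin{equation}\label{eq:height}
 \log\|f\|_\infty\le2^D\delta^{-4}.
\end{equation}

\begin{lemma}\label{lem:choice}
The frequencies can be chosen so that $\int f\le2$ and the following holds.
There is a set $\mathcal E\supset\supp f$ with $|\mathcal E|\lesssim D\delta$
such that, for every $x\notin\mathcal E$ and every vertex $\nu$,
\begin{enumerate}
\item[(i)] if $x\in U_\nu$, then $\lambda_\nu x\notin Z_\nu$;
\item[(ii)] if $x\in U_{\nu1}$, then
\begin{gather*}
 |H(fa_\nu,g_{\nu1})(x)-H(a_\nu,g_{\nu1})(x)|\le\delta,\\
 \M(fa_\nu,g_{\nu1})(x)\ge\M(a_\nu,g_{\nu1})(x)-\delta.
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
For large $\lambda_\nu$, (i) fails on a set of measure $O(\delta|U_\nu|)$. By
\eqref{eq:levels}, these sets have total measure $O(D\delta)$. For large
$\lambda$, the support of $f$ has measure $O(\delta)$.

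When the frequency of step $i$ tends to infinity, $f_i\to f_{i-1}$ weakly.
Let $\nu$ be an earlier vertex, and let $x$ be an interior point of
$U_{\nu1}$. The function $u\mapsto a_\nu(u)g_{\nu1}(v)/(x-u)$ is bounded and
compactly supported. Hence
$H(f_ia_\nu,g_{\nu1})(x)\to H(f_{i-1}a_\nu,g_{\nu1})(x)$. Each average in the
definition of $\M$ converges as well, so
$\liminf\M(f_ia_\nu,g_{\nu1})(x)\ge\M(f_{i-1}a_\nu,g_{\nu1})(x)$. Choose the
frequency so large that, for all earlier $\nu$, the errors are at most
$2^{-D}\delta$ outside one set of measure $2^{-D}\delta$, and so that
$|\int(f_i-f_{i-1})|\le2^{-D}$. Summing over $i$ proves the lemma.
\end{proof}

The next identity is the purpose of the construction.

\begin{lemma}\label{lem:copy}
Let $\omega$ be a leaf extending $\nu1$, and let
$x\in U_\omega\setminus\mathcal E$. If $f(u)a_\nu(u)\ne0$, then
$$
 g_\omega(v)=g_{\nu1}(v)\,\overline{g_{\nu1}(x)}\,g_\omega(x).
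$$
\end{lemma}

\begin{proof}
The function $g_\omega$ is the product of $g_{\nu1}$ and one factor for each
vertex $\nu'$ on the path from $\nu1$ to $\omega$. This factor is
$b(\lambda_{\nu'}\cdot)$ or $1-|b(\lambda_{\nu'}\cdot)|$, where $b$ is the
function chosen at $\nu'$. The leaf of $u$ extends $\nu0$, so it precedes
$\nu'$. Thus $u\in P_{\nu'}$, and $f(u)\ne0$ forces
$\alpha\lambda_{\nu'}u\in S_{\nu'}$. By \eqref{eq:line}, \eqref{eq:invariance}
and Lemma~\ref{lem:choice}(i), the factor takes the same value at $v$ and at
$x$.
\end{proof}

\section{Completion of the proof of Theorem~\ref{thm:main}}
\label{sec:completion}

\subsection{Two moments}
Choose unimodular numbers $\zeta_\nu$ so that each term of
$$
 \mathcal T=\sum_\nu\zeta_\nu\,\overline{g_{\nu1}}\,H(a_\nu,g_{\nu1})
$$
has nonnegative integral. By \eqref{eq:correlation} and \eqref{eq:levels},
$\int\mathcal T\ge c_0D|I_*|$. At most $D$ terms are nonzero at any point, so
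\eqref{eq:LT} gives
$$
 \int|\mathcal T|^2\le D\sum_\nu\|H(a_\nu,g_{\nu1})\|_2^2
 \lesssim D\sum_\nu|U_\nu|\lesssim D^2.
$$
By Cauchy--Schwarz, $|\{|\mathcal T|\ge c_1D\}|\ge c_1$ for some $c_1>0$
independent of $D$ and $\delta$. We now fix $\delta=c_2/D$, with $c_2<1$ so
small that
\begin{equation}\label{eq:bad}
 |\mathcal E|\le\tfrac12\min\{c_1,c_0|I_*|\}.
\end{equation}
For small $\eps$, \eqref{eq:height} and the choice of $D$ give
\begin{equation}\label{eq:height2}
 D^{2^D}\|f\|_\infty\le\exp(e^{2D})\le1/\eps .
\end{equation}

For a leaf $\omega$, let $z_\omega=\sum\zeta_\nu a_\nu$, summed over the
vertices $\nu$ for which $\omega$ extends $\nu1$. The summands are carried by
disjoint sets, so $|z_\omega|\le1$. For $x\in U_\omega\setminus\mathcal E$,
Lemma~\ref{lem:copy} gives
$$
 H(fz_\omega,g_\omega)(x)
 =g_\omega(x)\sum_\nu\zeta_\nu\,\overline{g_{\nu1}(x)}\,H(fa_\nu,g_{\nu1})(x).
$$
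Put $E=\{|\mathcal T|\ge c_1D\}\setminus\mathcal E$. Then $|E|\ge c_1/2$, and
by Lemma~\ref{lem:choice}(ii),
\begin{equation}\label{eq:leaf}
 |H(fz_\omega,g_\omega)(x)|\ge c_1D-1\qquad(x\in E\cap U_\omega).
\end{equation}

\subsection{One pair of functions}
Let the numbers $\Theta_\omega$ run through $R,R^2,\dots,R^{2^D}$, and put
$$
 f'(u)=f(u)\prod_\omega\Bigl(1+\operatorname{Re}
 \bigl(z_\omega(u)\,e(-\alpha\Theta_\omega u)\bigr)\Bigr),\qquad
 g'_\omega(v)=g_\omega(v)\,e(\Theta_\omega v).
$$
Then $0\le f'\le1/\eps$ by \eqref{eq:height2}. Expand the product and let
$R\to\infty$. By the Riemann--Lebesgue lemma, $f'\to f$ and
$f'e(\alpha\Theta_\omega\cdot)\to fz_\omega/2$ weakly. For $x\notin\supp f$
the kernel is bounded on $\supp f$, so
$$
 |H(f',g'_\omega)(x)|
 =\Bigl|\int f'(u)\,e(\alpha\Theta_\omega u)\,g_\omega(v)\frac{du}{x-u}\Bigr|
 \longrightarrow\tfrac12|H(fz_\omega,g_\omega)(x)|.
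$$
By \eqref{eq:leaf}, we can fix $R$ and a set $E'\subset E$ with
$|E'|\ge c_1/4$ such that $\int f'\le3$ and $|H(f',g'_\omega)|\ge c_1D/3$ on
$E'\cap U_\omega$ for every $\omega$.

Let $g'=\sum_\omega\pm g'_\omega$, so that $|g'|\le1$. For
$x\in E'\cap U_\omega$, reversing the sign of $g'_\omega$ changes
$H(f',g')(x)$ by $2H(f',g'_\omega)(x)$. Hence $|H(f',g')(x)|\ge c_1D/3$ for at
least half of all sign choices. Integrating in $x$, we find one choice for
which this holds on a subset of $E'$ of measure at least $c_1/8$.

Split $g'$ into the positive and negative parts of its real and imaginary
parts. For one of these, say $g''$, we have $|H(f',g'')|\gtrsim D$ on a subset
of $E'$ of measure bounded below. The functions $\eps f'/4$ and $g''$ take
values in $[0,1]$, so they are weak limits of indicators of finite unions of
intervals, contained in $\supp f$ and in $I_*$ respectively. For
$x\notin\supp f$, the value $H(\cdot,\cdot)(x)$ is weakly continuous in each of
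these two arguments. Approximating them one after the other gives $F$ and
$G$. This proves Theorem~\ref{thm:main}.

\section{The maximal function}\label{sec:max}

To prove Theorem~\ref{thm:max}, we keep $f$, $\delta$ and $\Theta_\omega$, and
prescribe translations instead of phases. Let $r_\omega(u)$ be the length of
the longest common initial segment of $\omega$ and the leaf of $u$. Put
\begin{gather*}
 f'(u)=f(u)\prod_\omega\frac D2\,
 \one_{\{\|\alpha\Theta_\omega u+r_\omega(u)/D\|\le1/D\}},\\
 G=\bigcup_\omega\{v\in U_\omega:\|\Theta_\omega v\|\le2/D\}.
\end{gather*}
Again $0\le f'\le1/\eps$. As $R\to\infty$, the point
$(\alpha\Theta_\omega u)_\omega$ equidistributes in the torus on every
interval. Hence $f'\to f$ weakly. Also $|G|\to4|I_*|/D$.

Let $V_\nu$ be the set of $x\in U_{\nu1}\setminus\mathcal E$ with
$\M(a_\nu,g_{\nu1})(x)>c_0$. By \eqref{eq:positive}, \eqref{eq:levels} and
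\eqref{eq:bad}, $\sum_\nu|V_\nu|\ge c_0D|I_*|/2$. Let $V'_\nu$ be the set of
$x\in V_\nu$ such that, with $\omega$ the leaf of $x$,
$$
 \Bigl\|\beta\Theta_\omega x-\frac{|\nu|}D\Bigr\|<\frac1{2D}
 \qquad\text{and}\qquad \M(f'a_\nu,g_{\nu1})(x)>\frac{c_0}2.
$$
By Lemma~\ref{lem:choice}(ii) and weak convergence, the second condition holds
at each point of $V_\nu$ once $R$ is large. Thus $|V'_\nu|\to|V_\nu|/D$. The
sets $V'_\nu$ are pairwise disjoint, so for large $R$ their union has measure
bounded below.

Let $x\in V'_\nu$, and suppose that $f'(u)a_\nu(u)g_{\nu1}(v)\ne0$. Then
$v\in U_\omega$ by Lemma~\ref{lem:copy}. Since $r_\omega(u)=|\nu|$,
\eqref{eq:line} gives $\|\Theta_\omega v\|\le2/D$, so $v\in G$. Therefore
$\M(f',\one_G)(x)>c_0/2$. Approximating $\eps f'/4$ weakly by indicators
proves Theorem~\ref{thm:max}.

\section{Wave packet estimates}\label{sec:packets}

We turn to Theorem~\ref{thm:upper}. The notation specific to the
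counterexample is no longer in force. Let $M$ be the uncentered
Hardy--Littlewood maximal operator, and put
$$
 M_sb=(M|b|^s)^{1/s},\qquad [b]_I=\inf_IMb,\qquad
 p_t(x)=t^{-1}(1+|x|/t)^{-10}.
$$
The quantity $[b]_I$ is comparable to the supremum of the means of $|b|$ over
intervals containing $I$. For an interval $I$ with center $c_I$, put
$\chi_I(x)=(1+(x-c_I)^2/|I|^2)^{-1}$. We use the Fefferman--Stein inequality
\cite{FS}
\begin{equation}\label{eq:FS}
 \int(Mb)^qw\lesssim\frac1{q-1}\int|b|^qMw\qquad(1<q\le2,\ w\ge0).
\end{equation}
We also fix a smooth function $\varphi\ge0$, supported in $[-1,1]$, with
$\int\varphi=1$ and $|\widehat\varphi(\zeta)|\lesssim e^{-|\zeta|^{1/2}}$.

\subsection{The wave packet representation}
Let $(\sbb_1,\sbb_2,\sbb_3)=(1,0,-1)$, and let $(\sa_1,\sa_2,\sa_3)$ be a
multiple of $(-\alpha,1,\alpha-1)$ with all $|\sa_j|\ge2$. The ratios
$\sbb_j/\sa_j$ are distinct. Fix a nonzero even Schwartz function $\phi$ with
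$|\phi(x)|\lesssim e^{-|x|^{1/2}}$, such that $\widehat\phi\ge0$ is supported in
a sufficiently small neighborhood of $0$. With $\phi_t=t^{-1}\phi(\cdot/t)$,
define
\begin{gather*}
 W_jb(c,\xi,t)=\int b(z)\,e^{i(\sa_j\xi+\sbb_j/t)(c-z)}\phi_t(c-z)\,dz,\\
 \I_Y(f,g,h)=\iiint_Y|W_1f\,W_2g\,W_3h|\,dc\,d\xi\,dt .
\end{gather*}
Integration in $\xi$ and $c$ gives
$$
 \iint W_1f\,W_2g\,W_3h\,d\xi\,dc
 =C\iint f(u)g(v)h(x)\,t^{-2}e^{iy/t}\,\Upsilon(y/t)\,dx\,dy,
$$
where $\Upsilon(y)=\int\phi(c+y)\phi(c+\alpha y)\phi(c)\,dc$. The function
$\Upsilon$ is even, and $\widehat\Upsilon\ge0$ is supported near $0$. Therefore
$\int_0^\infty\Upsilon(z)\cos z\,dz=0$ and
$\int_0^\infty\Upsilon(z)\sin z\,dz>0$. It follows that the integral of the
kernel over $t_0<t<t_1$ is a nonzero constant times
$y^{-1}\one_{t_0<|y|<t_1}$, up to an error $O(p_{t_0}(y)+p_{t_1}(y))$. So for
$|g|,|h|\le1$,
\begin{equation}\label{eq:representation}
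 \Bigl|\int H_{t_0,t_1}(f,g)\,h\Bigr|\lesssim\|f\|_1+\I_{\{t_0<t<t_1\}}(f,g,h).
\end{equation}
Plancherel's theorem in $\xi$ gives the single-scale bound
\begin{equation}\label{eq:single}
 t\int|W_1f\,W_2g\,W_3h|\,d\xi
 \lesssim(|f|*p_t)\,(|g|^2*p_t)^{1/2}(|h|^2*p_t)^{1/2}.
\end{equation}

\subsection{Tents and sizes}
Let $I(c,t)$ be the dyadic interval containing $c$ with $t\le|I(c,t)|<2t$. The
\emph{intervals of} a set $Y$ are the $I(c,t)$ with $(c,\xi,t)\in Y$. For a
dyadic interval $I$, the \emph{tent} of length $|I|$ and frequency $\xi_0$ is
$$
 T(I,\xi_0)=\{(c,\xi,t):c\in I,\ t\le|I|,\ |\xi-\xi_0|\le1/t\}.
$$
Let $T^j$ be the part of $T=T(I,\xi_0)$ where
$|\sa_j(\xi-\xi_0)+\sbb_j/t|\le c_3/t$. We fix $c_3\le2^{-8}$ so small that
$T^1,T^2,T^3$ are disjoint. The $j$-th \emph{size} of a function $F$ on $T$ is
$$
 \sup_T|F|+\Bigl(\frac1{|I|}\iiint_{T\setminus T^j}|F|^2\,dc\,d\xi\,dt\Bigr)^{1/2}.
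$$
We always measure $W_jb$ by the $j$-th size. By Cauchy--Schwarz,
\begin{equation}\label{eq:tent}
 \iiint_T|F_1F_2F_3|\lesssim|I|\prod_{j=1}^3(\text{$j$-th size of $F_j$ on $T$}).
\end{equation}
Let $F^*(\tau)$ be the infimum of the numbers $\sigma$ such that, after
removal of tents of total length at most $\tau$, the function $F$ has size at
most $\sigma$ on every tent. Removing tents successively for dyadic $\tau$ and
applying \eqref{eq:tent} gives
\begin{equation}\label{eq:holder}
 \iiint|F_1F_2F_3|\lesssim\int_0^\infty F_1^*F_2^*F_3^*\,d\tau .
\end{equation}
The embedding theorem of Do and Thiele \cite[Theorem 5.1]{DT}, in the cases
$p=\infty$ and $p=2$ and after the substitution $\sa_j\xi+\sbb_j/t$ for the
frequency, states that
\begin{equation}\label{eq:embedding}
 (W_jb)^*(\tau)\lesssim\min\{\|b\|_\infty,\ \tau^{-1/2}\|b\|_2\}
 \qquad(\tau\ge0).
\end{equation}
It holds for every Schwartz window with the same Fourier support as $\phi$,
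and so do \eqref{eq:single} and the two lemmas below. Let $W_j^{(k)}$ be the
transform with window $x^k\phi(x)$. Expanding the polynomial $1/\chi_I$ about
$c$ shows that
\begin{equation}\label{eq:localize}
 |W_jb|\lesssim\sum_{k=0}^2|W_j^{(k)}(b\chi_I)|
 \qquad(c\in I,\ t\le4|I|).
\end{equation}

\subsection{Sizes above a Lipschitz graph}

\begin{lemma}\label{lem:size}
Let $\rho>0$ be $1$-Lipschitz, and suppose that the mean of $|b|$ over
$[x-r,x+r]$ is at most $\mu$ whenever $r\ge\rho(x)$. Fix $j$, $\xi_0\in\R$ and
$0<\epsilon\le\frac1{10}$, and put
$$
 b^\sharp(x)=\int b(z)\,e^{i\sa_j\xi_0(x-z)}\,\varphi_{\epsilon\rho(z)}(x-z)\,dz .
$$
\begin{enumerate}
\item[(i)] We have $|b^\sharp|\lesssim\mu/\epsilon$. For $V\ge1$, the
restriction of $W_j(b-b^\sharp)$ to $\{t\ge\rho(c),\ |\xi-\xi_0|\le V/t\}$ has
size $O(V\epsilon\mu)$ on every tent.
\item[(ii)] The restriction of $W_jb$ to $\{t\ge\rho(c)\}$ has size $O(\mu)$
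on every tent.
\item[(iii)] On tents of frequency $\xi_0$, this restriction has size
$$
 \lesssim\epsilon\mu+\sup_x\Bigl|\int b(z)\,e^{-i\sa_j\xi_0z}\,
 \varphi_{\epsilon\rho(x)}(x-z)\,dz\Bigr|.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
On the support of the integrand defining $b^\sharp$ we have
$\rho(z)=(1+O(\epsilon))\rho(x)$. This gives the bound for $|b^\sharp|$. If
$t\ge\rho(c)$, then $\rho(z)\le t+|c-z|$. The mean value theorem therefore
gives, on the set in (i),
$$
 |W_j(b-b^\sharp)|\lesssim V\epsilon\int|b(z)|\,\frac{\rho(z)}t\,p_t(c-z)\,dz
 \lesssim V\epsilon\mu .
$$
When $t\le\rho(z)/2$ we have $|c-z|\ge\rho(z)/2$. Hence the integral of
$t^{-1}\rho(z)p_t(c-z)$ against $dc\,dt/t$ over
$\{c\in I,\ \rho(c)\le t\le|I|\}$ is $O(\chi_I(z))$. If this region is
nonempty, then $\int|b|\chi_I\lesssim\mu|I|$. So the restriction in (i) has
$L^1$ norm $O(V\epsilon\mu|I|)$ on each tent over $I$, and (i) follows.

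For (ii), apply (i) with $\epsilon=\frac1{10}$ and the frequency of the tent,
and apply \eqref{eq:embedding} to $b^\sharp$. For (iii), replace $\rho(z)$ by
$\rho(x)$ in the definition of $b^\sharp$. The new function is bounded by the
supremum in (iii). The error at $x$ is at most $C\epsilon$ times the mean of
$|b|$ over $|z-x|\le2\epsilon\rho(x)$. It satisfies the hypothesis of the lemma
with $C\epsilon\mu$ in place of $\mu$, so (ii) applies to it.
\end{proof}

For a nonempty set $Y$ on which $t$ is bounded below, put
\begin{equation}\label{eq:rhoY}
 \rho_Y(x)=\inf\{t+|x-c|:(c,\xi,t)\in Y\}.
\end{equation}
Part (ii) with $\rho=\rho_Y$ shows that $\one_YW_jb$ has size $O(\mu)$ whenever
$[b]_I\le\mu$ for all intervals $I$ of $Y$.

\subsection{An estimate with a single logarithm}

\begin{lemma}\label{lem:crude}
Let $N$ be large, $s=2-1/\log N$ and $|b|\le N$. Let $Y$ be a measurable set on
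which $t$ is bounded above and below, and let $U$ be the union of its
intervals. If $[b]_I\lesssim[w]_I$ for all these intervals, then
$$
 \I_Y(b,g,h)\lesssim\log N\int_U(Mw+N^{-1})\,M_sg\,M_sh .
$$
If instead $\one_YW_1b$ has size at most $\sigma$ on every tent, the same holds
with $\sigma$ in place of $Mw$. In that case
\begin{equation}\label{eq:crude}
 \I_Y(b,g,h)\lesssim(\log N)^2(\sigma+N^{-1})\|g\|_2\|h\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ be a maximal interval of $Y$. Stop at the maximal intervals
$I'\subset I$ of $Y$ for which $[\,\cdot\,]_{I'}>C[\,\cdot\,]_I$ for one of
$w$, $|g|^s$, $|h|^s$. For large $C$ their total length is at most $|I|/2$. Let
$Y_I$ be the set of points of $Y$ whose interval lies in $I$ but in no $I'$.
Normalize $|I|=[|g|^s]_I=[|h|^s]_I=1$, and in the first case put
$\sigma=[w]_I$. By Lemma~\ref{lem:size}, \eqref{eq:embedding} and
\eqref{eq:localize},
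$$
 (\one_{Y_I}W_1b)^*(\tau)\lesssim\min\{\sigma,N\tau^{-1/2}\}.
$$
For $\tau\ge1$, split $g$ at the height $\tau^{1/s}$. The upper part has
$[\,\cdot\,]\lesssim\tau^{1/s-1}$ on the intervals of $Y_I$. The product of the
lower part and $\chi_I$ has $L^2$ norm $O(\tau^{1/s-1/2})$. Hence
$$
 (\one_{Y_I}W_2g)^*(\tau)\lesssim\min\{1,\tau^{1/s-1}\},
$$
and likewise for $h$. Since $2/s-2\le-1+1/\log N$, splitting the integral in
\eqref{eq:holder} at $\tau=N^6$ gives $\I_{Y_I}\lesssim\sigma\log N+N^{-1}$.

Repeat the argument in each $I'$. The sets $I\setminus\bigcup I'$ so obtained
are disjoint and have measure at least $|I|/2$, so summation gives the first
two assertions. By \eqref{eq:FS}, $\|M_sg\|_2^2\lesssim\log N\,\|g\|_2^2$, which
gives \eqref{eq:crude}.
\end{proof}

\section{The local estimate}\label{sec:local}

Let $A$ be large, $L=\log A$, $\ell=\log L$ and $I_0=[0,1)$.

\begin{proposition}\label{prop:local}
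Let $0\le f\le A$, $[f]_{I_0}\le1$, $|g|,|h|\le1$ and $0<t_0\le1$. There is an
open set $\Omega$ with $|\Omega|\le\frac14$ such that
$\I_\X(f,g,h)\lesssim\ell^{10}$, where
$$
 \X=\{(c,\xi,t):c\in I_0,\ \rho(c)\le t\le1\},\qquad
 \rho=\max\{t_0,\dist(\cdot,\Omega^c)\}.
$$
\end{proposition}

The proof occupies this section. By \eqref{eq:single}, the part of $f$ outside
$3I_0$ contributes $O(1)$, so we assume that $f$ vanishes there. The set
$\Omega$ will contain $\{Mf>C\}$. Thus $[f]_I\lesssim1$ for the intervals of
$\X$, and $\one_\X W_1f$ has size $O(1)$. By \eqref{eq:single} again, we may
assume that $g$ and $h$ also vanish outside $3I_0$. We use the parameters
$$
 \epsilon=L^{-2},\qquad B=L^4,\qquad m=\lceil L^{15}\rceil,\qquad V=m^4,
$$
and a power of two $\eta\approx A^{-10}$.

\subsection{The frequencies of \texorpdfstring{$f$}{f}}
Take three shifted dyadic grids such that every interval lies in a grid
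interval at most six times as long. In each grid, start with $w=1$ on the unit
intervals meeting $3I_0$. Go through their subintervals $J$ of length at least
$\epsilon t_0$, in order of decreasing length. An \emph{update} on $J$
multiplies $w$ on $J$ by $\exp(\epsilon^2\cos(\theta z+\vartheta))$ for some
real $\theta,\vartheta$. Perform updates on $J$ as long as one of them raises
$$
 \int(f\log w-w)
$$
by at least $\epsilon^3|J|$. This quantity starts at $O(1)$ and never exceeds
$\int f\log f\lesssim L$. So the update intervals, counted with multiplicity,
have total length $O(L^7)$.

When $J$ is finished, the inequality $e^x\le1+x+x^2$ for $|x|\le1$ gives
$$
 \int_J(f-w)\cos(\theta z+\vartheta)\,dz\le\epsilon|J|+\epsilon^2\int_Jw
$$
for all $\theta,\vartheta$. Taking the cosine equal to $-1$ gives
$\int_Jw\le2\int_Jf+|J|$. Thus, at that moment,
\begin{equation}\label{eq:uniform}
 \sup_\theta\Bigl|\int_J(f-w)\,e^{-i\theta z}\,dz\Bigr|\lesssim\epsilon|J|
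 \qquad\text{if }\int_Jf\lesssim\frac{|J|}\epsilon .
\end{equation}

For each update in each grid, let $Q$ be the concentric dilate of its interval
by $L^3$, and let $\theta_Q$ be its frequency. We count the intervals $Q$ with
multiplicity, and put
$$
 \Omega=\{Mf>C\}\cup\Bigl\{M\Bigl(\sum_Q\one_{10BQ}\Bigr)>CL^{14}\Bigr\}.
$$
Then $|\Omega|\le\frac14$ for large $C$. For a dyadic interval $J$, define
\begin{gather*}
 \Theta(J)=\{Q:2|Q|\ge|J|,\ J\subset10BQ\},\\
 \Gamma(J)=\Bigl\{\sum_{Q\supset J}n_Q\theta_Q:n_Q\in\Z,\ \sum|n_Q|\le m\Bigr\}.
\end{gather*}
Both sets grow as $J$ shrinks. Each $10BQ$ with $Q\in\Theta(J)$ fills a fixed
proportion of $10BJ$. Hence
\begin{equation}\label{eq:rank}
 \#\Theta(J)\le m\qquad\text{if }\dist(J,\Omega^c)\le3B|J|.
\end{equation}

\begin{lemma}\label{lem:chang}
There is a family of tents $T(I,\xi_0)$, of total length at most $A^2$, with
\begin{equation}\label{eq:top}
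 \dist(\sa_1\xi_0,\Gamma(I))\le4V/|I|,
\end{equation}
whose union $\mathcal F$ satisfies $\I_{\X\setminus\mathcal F}(f,g,h)\lesssim1$.
\end{lemma}

\begin{proof}
Let $\X'$ be the part of $\X$ where $\dist(\sa_1\xi,\Gamma(I(c,t)))>V/t$. We
claim that $\one_{\X'}W_1f$ has size $O(\epsilon)$ on every tent $T$. Let
$\xi_0$ be the frequency of $T$, let $Y=T\cap\X'$, and let $\rho_Y\ge\rho$ be
as in \eqref{eq:rhoY}. By Lemma~\ref{lem:size}(iii), it suffices to show that
\begin{equation}\label{eq:coefficient}
 \Bigl|\int f(z)\,e^{-i\sa_1\xi_0z}\varphi_r(x-z)\,dz\Bigr|\lesssim\epsilon,
 \qquad r=\epsilon\rho_Y(x).
\end{equation}
We may assume that $[x-r,x+r]$ meets $3I_0$. Choose a grid interval $J$ of
length at most $12r$ containing it. The mean of $f$ on $J$ is
$O(1/\epsilon)$. By \eqref{eq:uniform} and Fourier inversion for $\varphi$, we
may replace $f$ in \eqref{eq:coefficient} by the function $w$ present when $J$
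was finished.

Choose $(c,\xi,t)\in Y$ with $t+|x-c|\le2\rho_Y(x)$. For each update on $J$ or
on an ancestor of $J$, the interval $Q$ contains $I(c,t)$. By \eqref{eq:rank}
there are at most $m$ such updates. Expand the exponential to order $m$. On
$J$, the function $w$ is then within $e^{-m}$ of a trigonometric polynomial
with frequencies in $\Gamma(I(c,t))$, whose coefficients have absolute sum at
most $e^m$. These frequencies are at distance at least $V/(2t)\ge m^3/r$ from
$\sa_1\xi_0$. The decay of $\widehat\varphi$ gives \eqref{eq:coefficient} and
proves the claim.

Since $\|f\|_2^2\lesssim A$, \eqref{eq:embedding} gives tents of total length
at most $A^2$ outside which $W_1f$ has size at most $\epsilon$. Replace each
such tent $T(I',\xi_0)$ by the tents $T(I,\xi_0)$, where $I$ runs over the
maximal dyadic subintervals of $I'$ satisfying \eqref{eq:top}. The new tents
contain all points of the old ones that lie in $\X\setminus\X'$. So
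$\one_{\X\setminus\mathcal F}W_1f$ has size $O(\epsilon)$, and
\eqref{eq:crude} with $N=A$ completes the proof.
\end{proof}

\subsection{Frequency sets with few scales}
Call a finite set $\Xi\subset\R$ \emph{simple} if its nonzero differences lie
in at most $L^{17}$ of the sets $\{2^k\le|\zeta|<2^{k+1}\}$. For any real
$\theta_1,\dots,\theta_{2m}$, the set
\begin{equation}\label{eq:gap}
 \Bigl\{\sum n_i\theta_i:n_i\in\Z,\ |n_i|\le\eta^{-4}\Bigr\}
\end{equation}
is simple. Indeed, suppose that $n$ of its nonzero differences increase in
absolute value by factors of at least $2$. Their subset sums are distinct, so
$2^n\le(5n\eta^{-4})^{2m}$ and $n\lesssim mL$.

For functions $g',h'$, write $E(g',h')=\|g'\|_2^2+\|h'\|_2^2+m^{-1}$.

\begin{lemma}\label{lem:few}
Let $\mathcal J$ be a partition of $I_0$ into dyadic intervals, and let $\Xi_J$
be a simple set for each $J\in\mathcal J$. Let $Y_J$ consist of the points of
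$\X$ with $c\in J$ and $t\le3|J|$ for which
$$
 t\ge\eta^2|J|\qquad\text{or}\qquad\dist(\xi,\Xi_J)\le5V/t .
$$
If $|g'|,|h'|\le2$, then $\sum_J\I_{Y_J}(f,g',h')\lesssim\ell^9E(g',h')$.
\end{lemma}

\begin{proof}
Fix $J$ with $Y_J\ne\varnothing$. By \eqref{eq:localize} we may replace $g',h'$
by $g'\chi_J,h'\chi_J$. Put $G=(|g'|^2+|h'|^2)\chi_J^2$. By \eqref{eq:single},
the part of $f$ outside $20J$ contributes $O(\int G)$. On $20J$ we have
$\rho<32|J|$.

Let $\mathcal D$ consist of one power of two below $t_0$ and of all powers of
two $d\le32|J|$ such that $d\ge\eta^2|J|$ or $\frac14\le d|\xi-\xi'|\le40V$ for
some $\xi,\xi'\in\Xi_J$. Then $\#\mathcal D\le L^{18}$. For consecutive
$d<d'$ in $\mathcal D$, put
$$
 f_d=f\,\one_{20J}\one_{\{d\le\rho<d'\}},\qquad
 \bar f_d(x)=\int f_d(z)\,\varphi_{\rho(z)/10}(x-z)\,dz .
$$
Then $\sum_d\bar f_d\lesssim\one_{30J}$, and $[f_d]_I\lesssim[\bar f_d]_I$ for
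the intervals of $\X$. We claim that
\begin{equation}\label{eq:class}
 \I_{Y_J}(f_d,g',h')\lesssim\ell^2\int(M^3\bar f_d+L^{-18})\,G ,
\end{equation}
where $M^3$ is the third iterate of $M$. We consider three ranges of $t$.

\smallskip\noindent\emph{Case 1: $t\le2d$.}
If $t\le d/2$, then $\rho(c)\le d/2$, so $f_d$ vanishes within $d/2$ of $c$.
Hence $f_d*p_t(c)\lesssim(t/d)M\bar f_d(c)$ throughout this range, and
\eqref{eq:single} gives the claim.

\smallskip\noindent\emph{Case 2: $t\ge d'$.}
Divide the $\xi$-axis into intervals $\gamma$ of length $\Delta=1/d'$. For
$\xi\in\gamma$, the three transforms do not change if the functions are
replaced by smooth Fourier projections $f_\gamma,g_\gamma,h_\gamma$ to the
$C\Delta$-neighborhoods of $\sa_j\gamma$. Since $f_d$ lives where $\rho<d'$, we
have $|f_\gamma|\lesssim f_d*p_{d'}\lesssim1$. Also
$[f_\gamma]_I\lesssim[\bar f_d]_I$ for the intervals in question. Apply
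Lemma~\ref{lem:crude} with $N=L^{101}$, and then \eqref{eq:FS}. The interval
$\gamma$ contributes at most
\begin{equation}\label{eq:band}
 C\ell^2\int(M^2\bar f_d+L^{-18})(|g_\gamma|^2+|h_\gamma|^2).
\end{equation}
By Bessel's inequality,
$\sum_\gamma(|g_\gamma|^2+|h_\gamma|^2)\lesssim G*p_{1/\Delta}$. This gives the
claim.

\smallskip\noindent\emph{Case 3: $2d<t<d'$.}
Here $d'\le\eta^2|J|$, so $\dist(\xi,\Xi_J)\le5V/t$. Every distance between
points of $\Xi_J$ is below $1/d'$ or above $20V/d$. Thus $\Xi_J$ splits into
clusters. Choose a point $\xi_0$ in each cluster. Our points lie in the regions
$|\xi-\xi_0|\le6V/t$, and these lie over disjoint $\xi$-intervals $\gamma$ of
length $\Delta=6V/d$. Define $g_\gamma,h_\gamma$ as in Case 2.

In each region, write $f_d=f_d^\sharp+(f_d-f_d^\sharp)$ by
Lemma~\ref{lem:size}, with $L^{-100}$ as the small parameter. We have
$|f_d^\sharp|\le L^{101}$ and $[f_d^\sharp]_I\lesssim[\bar f_d]_I$, so the first
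term satisfies \eqref{eq:band}. The second term is $O(A)$, and its transform
has size $O(VL^{-100})=O(L^{-40})$ on the region. By \eqref{eq:crude} it
contributes $O(L^{-38}\|g_\gamma\|_2\|h_\gamma\|_2)$. Summing over $\gamma$
completes the proof of \eqref{eq:class}.

\smallskip
It remains to sum over $d$ and $J$. For sequences of length at most $L^{18}$,
the norms with exponents $1$ and $q=1+1/\ell$ are comparable. By
\eqref{eq:FS}, duality, and the bound $O(\ell)$ for $M$ on the dual of
$L^{\ell/q}$, we have
$\|\sum_dMb_d\|_\ell\lesssim\ell^2\|\sum_d|b_d|\|_\ell$. Three applications give
$\|\sum_dM^3\bar f_d\|_\ell\lesssim\ell^6|J|^{1/\ell}$. Since $G$ is bounded and
$x^{1-1/\ell}\lesssim x+m^{-1}$, H\"older's inequality gives
$$
 \I_{Y_J}(f,g',h')\lesssim\ell^8\Bigl(\int(|g'|^2+|h'|^2)\chi_J^2+\frac{|J|}m\Bigr).
$$
Finally, $\int\chi_J^2|b|\lesssim\int_JMb$ for every $b$, so
$\|\sum_J\chi_J^2\|_\ell\lesssim\ell$ by duality. A second application of
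H\"older's inequality proves the lemma.
\end{proof}

\subsection{A filtration}
Lemma~\ref{lem:few} requires a fixed frequency set, whereas $\Gamma(I(c,t))$
may change $m$ times as $t$ decreases. We use orthogonality to sum over these
changes.

Put $\tau_Q(x)=(|Q|-\dist(x,Q)/B)_+$, and let $\tau_{(r)}(x)$ be the $r$-th
largest of these numbers, or $0$ if there are fewer than $r$. Define
$$
 \rho_0=1,\qquad \rho_r=\min\bigl\{1,\max\{\tau_{(r)},\rho/B\}\bigr\}
 \quad(1\le r\le m+1).
$$
These functions are $B^{-1}$-Lipschitz and decrease in $r$. If
$\tau_Q(c)\ge t$, then $Q\in\Theta(I(c,t))$. By \eqref{eq:rank},
\begin{equation}\label{eq:last}
 t>\rho_{m+1}(c)\qquad\text{on }\X.
\end{equation}
Let $\mathcal J_r$ be the partition of $3I_0$ into the maximal dyadic intervals
with $|J|\le\inf_J\rho_r$. On such an interval, $\rho_r\le3|J|$. Hence
$\dist(J,\Omega^c)\le3B|J|$ and $\#\Theta(J)\le m$.

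Divide each $J\in\mathcal J_r$ into \emph{short intervals} of length $\eta|J|$.
Fix a partition of $\R/2\pi\Z$ into $1/\eta$ equal arcs. Subdivide each short
interval according to the arcs containing the points
\begin{equation}\label{eq:bohr}
 (\sa_j/\sa_1)\,\theta_Qz\qquad(j=2,3,\ Q\in\Theta(J)).
\end{equation}
The resulting partitions of $3I_0$ become finer as $r$ increases. For
$1\le r\le m+1$, let $\mathbb E_r$ be the associated conditional expectation,
and put $\mathbb E_0=0$. By averaging over rotations of the arcs, we may assume
that for every $r$ all the points \eqref{eq:bohr} stay at distance at least
$\eta^2$ from the endpoints of the arcs, except for $z$ in a set of measure
$O(m^2\eta)$.

In the next two lemmas, $g',h'$ vanish outside $3I_0$ and $|g'|,|h'|\le2$.

\begin{lemma}\label{lem:above}
If $\mathbb E_rg'=0$ or $\mathbb E_rh'=0$, then
$\I_{\X\cap\mathcal F\cap\{t>\rho_r(c)\}}(f,g',h')\lesssim A^{-3}$.
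\end{lemma}

\begin{proof}
The region is empty for $r=0$. Let $r\ge1$, and say that $\mathbb E_rg'=0$. Let
$T(I,\xi_0)$ be a tent from Lemma~\ref{lem:chang} that meets $\{t>\rho_r(c)\}$.
Then $\rho_r\le2|I|$ on $BI$. Each $J\in\mathcal J_r$ meeting $BI$ therefore
has $|J|\le2|I|$, and $\Theta(J)$ contains every $Q\supset I$. By
\eqref{eq:top}, $e^{-i\sa_2\xi_0z}$ varies by $O(V\eta)$ on each set of the
partition inside $J$. Hence $g'e^{-i\sa_2\xi_0z}$ has mean $O(V\eta)$ on every
short interval of $J$.

Apply Lemma~\ref{lem:size}(iii), with the graph $\rho_r$ and the small
parameter $\eta^{1/2}$, to the restriction of $g'$ to these intervals $J$. Its
transform has size $O(\eta^{1/2})$ on the part of the tent above the graph. The
rest of $g'$ vanishes on $BI$, so its transform on the tent is
$O(\exp(-c\sqrt{B|I|/t}))$ by the decay of $\phi$. Both sizes are $O(A^{-5})$.
The other two factors have size $O(1)$. We conclude by summing
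\eqref{eq:tent} over the tents.
\end{proof}

\begin{lemma}\label{lem:below}
If $\mathbb E_rg'=g'$ or $\mathbb E_rh'=h'$, then
$\I_{\X\cap\{t\le\rho_r(c)\}}(f,g',h')\lesssim\ell^9E(g',h')$.
\end{lemma}

\begin{proof}
Say that $\mathbb E_rg'=g'$. On a short interval $J'\subset J$, the function
$g'$ is a step function on a torus, evaluated at the points \eqref{eq:bohr}.
Replace this step function by its Fej\'er mean of order $\eta^{-4}$ in each
variable. We obtain a trigonometric polynomial $P_{J'}$ on $\R$ with
$|P_{J'}|\le2$, whose frequencies lie in $\sa_2\Xi_J$ for a set $\Xi_J$ of the
form \eqref{eq:gap}. Let $\tilde g=\sum P_{J'}\one_{J'}$. By the choice of the
arcs, $\|g'-\tilde g\|_2^2\lesssim m^2\eta$. By \eqref{eq:crude} we may replace
$g'$ by $\tilde g$.

Lemma~\ref{lem:few} handles the sets $Y_J$. At the remaining points with
$c\in J'$, we have $t<\eta^2|J|$ and $W_2P_{J'}=0$. There
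$W_2\tilde g=W_2(\tilde g-P_{J'})$, and $\tilde g-P_{J'}$ vanishes on $J'$. By
\eqref{eq:single}, these points contribute at most
$$
 C\int_0^{\eta^2|J|}\int_{J'}\Bigl(1+\frac{\dist(c,\partial J')}t\Bigr)^{-4}
 dc\,\frac{dt}t\lesssim\eta|J'|.
$$
The sum over $J'$ is $O(\eta)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
By Lemma~\ref{lem:chang}, it suffices to integrate over $\X\cap\mathcal F$. By
\eqref{eq:last} and Lemma~\ref{lem:above}, we may replace $g,h$ by
$\mathbb E_{m+1}g,\mathbb E_{m+1}h$. For a set $S$ of integers, write
$$
 g_S=\sum_{r\in S,\ 1\le r\le m+1}(\mathbb E_r-\mathbb E_{r-1})g,
$$
and define $h_S$ in the same way. If $S$ is an interval of integers, then
$|g_S|,|h_S|\le2$. Two distinct indices lie in the lower and upper halves
$S^-,S^+$ of exactly one dyadic block $S$. Therefore
\begin{equation}\label{eq:RM}
 \mathbb E_{m+1}g\otimes\mathbb E_{m+1}h
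 =\sum_rg_{\{r\}}\otimes h_{\{r\}}
 +\sum_S\bigl(g_{S^-}\otimes h_{S^+}+g_{S^+}\otimes h_{S^-}\bigr).
\end{equation}
We show that each term $g'\otimes h'$ contributes $O(\ell^9E(g',h'))$.

For a block $S$, let $r=\max S^-$. One factor is annihilated by $\mathbb E_r$
and the other is fixed by it. Lemmas~\ref{lem:above} and \ref{lem:below} give
the bound.

For a diagonal term, these lemmas handle the regions $t>\rho_{r-1}(c)$ and
$t\le\rho_r(c)$. Consider a point of $\X$ with $\rho_r(c)<t\le\rho_{r-1}(c)$
that lies in a tent $T(I,\xi_0)$ of $\mathcal F$. Let $c\in J\in\mathcal J_{r-1}$.
Every $Q\supset I$ has $\tau_Q(c)=|Q|\ge t>\tau_{(r)}(c)$. So $\tau_Q(c)$ is among
the $r-1$ largest values, and $|Q|\ge\rho_{r-1}(c)\ge|J|$. Thus
$Q\in\Theta(J)$. By \eqref{eq:top}, $\xi$ lies within $5V/t$ of the set
\eqref{eq:gap} generated by the numbers $\theta_Q/\sa_1$, $Q\in\Theta(J)$.
Lemma~\ref{lem:few} now gives the bound.

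There are $O(m)$ nonzero terms in \eqref{eq:RM}, and each index occurs in
$O(\log m)=O(\ell)$ of them. By orthogonality, the sum of $E(g',h')$ over these
terms is $O(\ell)$. This proves the proposition.

\section{Completion of the proof of Theorem~\ref{thm:upper}}\label{sec:global}

We may assume that $\lambda=1$ and $f\ge0$. Let $\Omega_0=\{Mf>1\}$, so that
$|\Omega_0|\lesssim\|f\|_1$. Let $E$ be a subset of finite measure of
$\{|H_{t_0,t_1}(f,g)|>1\}\setminus\Omega_0$. By \eqref{eq:representation},
there is a function $h$ with $|h|=\one_E$ such that
$$
 |E|\lesssim\|f\|_1+\I_{\{t_0<t<t_1\}}(f,g,h).
$$
Put $d(c)=\dist(c,\Omega_0^c)$. For $t<d(c)$, the right-hand side of
\eqref{eq:single} is $O((t/d(c))^3)$, so these points contribute
$O(|\Omega_0|)$. At the other points, $[f]_{I(c,t)}\lesssim1$.

Define $A_k$ by $\log\log A_k=2^k\ell_0$, where $\ell_0$ is a large constant.
Write $f=\sum_{k\ge0}f_k$, where $f_0=f\one_{\{f\le A_0\}}$ and
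$f_k=f\one_{\{A_{k-1}<f\le A_k\}}$. Fix $k$, and put $A=A_k$, $L=\log A$ and
$\ell=\log L$.

Consider first the points with $[f_k]_{I(c,t)}\approx2^{-i}\le L^{-8}$. Their
intervals cover a set of measure $O(2^i\|f_k\|_1)$, and $W_1f_k$ has size
$O(2^{-i})$ on them. By Lemma~\ref{lem:crude} with $N=2^iA$, they contribute
$$
 \lesssim(L+i)^2\,2^{-i/2}\,(\|f_k\|_1|E|)^{1/2}.
$$
The sum over $i$ is $O(L^{-1}(\|f\|_1|E|)^{1/2})$.

The remaining intervals satisfy $L^{-8}\le[f_k]_I\lesssim1$. Take a maximal one,
rescale it to $I_0$, and apply Proposition~\ref{prop:local} to $f_k/[f_k]_I$
with $A^2$ in place of $A$. The points above the graph contribute
$O(\ell^{10}|I|[f_k]_I)$. If $t<\dist(c,\Omega^c)$, then at least half of
$I(c,t)$ lies in $\Omega$. The intervals of such points thus cover at most half
of $I$, and we repeat the argument in the maximal ones. The selected intervals
have disjoint subsets of half their measure. Hence their total contribution is
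$$
 \lesssim\ell^{10}\int_{\{Mf_k\ge L^{-8}\}}\min\{Mf_k,1\}
 \lesssim\ell^{11}\|f_k\|_1\lesssim\int\Phi(f_k).
$$
Summing over $k$ gives $|E|\lesssim\int\Phi(f)+(\|f\|_1|E|)^{1/2}$, and so
$|E|\lesssim\int\Phi(f)$. This proves \eqref{eq:modular}. The last assertion of
Theorem~\ref{thm:upper} follows from Fatou's lemma.

\section{Applications}\label{sec:app}

\begin{remark}
Suppose that \eqref{eq:modular} holds for $H$ with some function $\Phi$ such
that $\Phi(0)=0$. Apply it to the sets of Theorem~\ref{thm:main}, with
$\lambda=c\,\eps\log\log(1/\eps)$. This gives $\Phi(t)\gtrsim t\log\log t$ for
all large $t$. Thus the optimal Orlicz class lies between $L\log\log L$ and
$L(\log\log L)^{11}$.
\end{remark}

\begin{remark}
As for the spheres in \cite{LLWW}, passing to the Hardy space does not restore
the endpoint. By \eqref{eq:LT}, the indicators in The\-o\-rem~\ref{thm:main} may be
replaced by their Fej\'er means $f,g$ of large order. For every $R$,
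$$
 \bigl|H\bigl(e(-\alpha R\,\cdot)f,\ e(R\,\cdot)g\bigr)\bigr|=|H(f,g)|.
$$
For large $R$, each modulated function has spectrum in a half-line, so its
$H^1$ norm is comparable to its $L^1$ norm. Hence $H$ maps neither
$H^1\times L^\infty$ into $L^{1,\infty}$ nor $H^1\times H^1$ into
$L^{1/2,\infty}$.
\end{remark}

Bourgain \cite{Bo} proved that the averages
$$
 A_N(f,g)(x)=\frac1N\sum_{n=1}^Nf(T^{an}x)\,g(T^{bn}x)
$$
converge almost everywhere for bounded $f$ and $g$. The maximal ergodic theorem
extends this to $L^1\times L^\infty$, and Lacey \cite{La} extended it to
$p,q>1$ with $1/p+1/q<3/2$. Assani and Buczolich \cite{AB} showed that it fails
on $L^1\times L^1$. Theorem~\ref{thm:max} shows that it fails on $L^1\times L^q$
for every finite $q$.

\begin{corollary}\label{cor:ergodic}
Let $T$ be an invertible ergodic measure-preserving transformation of a
nonatomic standard probability space, and let $a,b$ be distinct nonzero
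integers. There are nonnegative functions $f\in L^1$ and
$g\in\bigcap_{q<\infty}L^q$ with $\sup_NA_N(f,g)=\infty$ almost everywhere.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:max} with $\alpha=b/a$ and $\log\log(1/\eps)=2^j$, where
$j$ is large. After a reflection if necessary, there is a finite union $E$ of
compact intervals, of measure bounded below, on which
$$
 \sup_{t>0}\frac1t\int_0^t\one_F(x+as)\one_G(x+bs)\,ds>c\,\eps .
$$
By compactness, finitely many $t$ suffice. Since $F$ and $G$ are finite unions
of intervals, the Riemann sums with step $1/n$ converge uniformly in $x$. For
large $n$, identify the points of $n^{-1}\Z\cap[-2,2]$ with the levels of a
Rokhlin tower of measure at least $\frac12$. We obtain $f_j\ge0$ with
$\|f_j\|_1\lesssim1$, and an indicator $g_j$ with $\|g_j\|_1\lesssim2^{-j}$,
such that $\sup_NA_N(f_j,g_j)\ge c$ on a set $E_j$ of measure bounded below.

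Put $f'=\sum j^{-2}f_j$ and $g'=\sum j^3g_j$. Then $f'\in L^1$, $g'\in L^q$ for
all finite $q$, and $\sup_NA_N(f',g')=\infty$ on $\limsup E_j$. This set has
positive measure. Finally, let $f=\sum_{k\in\Z}2^{-|k|}f'\circ T^k$ and
$g=\sum_{k\in\Z}2^{-|k|}g'\circ T^k$. Then
$A_N(f,g)\ge4^{-|k|}A_N(f',g')\circ T^k$ for every $k$, and ergodicity completes
the proof.
\end{proof}

\end{document}
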